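\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\htop}{h_{\mathrm{top}}}

\title{Volume Entropy and Ricci Flow without Curvature Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E20, 37D40, 53C23}
\keywords{volume entropy, Ricci flow, Ricci flow with surgery, minimizing geodesic, hyperbolic surface}

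\begin{document}

\begin{abstract}
On a closed surface of negative Euler characteristic, we prove that the volume entropy strictly decreases along the normalized Ricci flow starting from any metric of nonconstant curvature, and we find the optimal rate. Manning proved this monotonicity for negatively curved metrics; our result removes the curvature hypothesis. The main ingredient is the sharp inequality
\[
 h(g(t_2))^{-2}\ge h(g(t_1))^{-2}+\frac{2}{n-1}(t_2-t_1),\qquad t_1<t_2,
\]
for every Ricci flow on a closed $n$-manifold of positive volume entropy $h$. Equality characterizes constant negative curvature. In dimension three, the inequality also holds for Ricci flow with surgery.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a smooth, closed, connected Riemannian manifold with $n\ge2$, and let $B(o,r)$ denote a metric ball in its universal cover $\widetilde M$. The volume entropy of $g$ is
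\[
 h(g):=\lim_{r\to\infty}\frac1r\log\vol B(o,r).
\]
The limit exists and does not depend on $o$ \cite{Manning1979}. Suppose that $M$ is a surface with $\chi(M)<0$ and area $2\pi|\chi(M)|$. Katok showed that $h(g)\ge1$, the value attained by hyperbolic metrics \cite{Katok}. Hamilton showed that the normalized Ricci flow
\begin{equation}\label{eq:normalized}
 \partial_tg=-2(K+1)g,
\end{equation}
where $K$ is the Gauss curvature, exists for all time and carries every such metric to a hyperbolic one \cite{HamiltonSurfaces}. In 2004, Manning proved that the entropy decreases along \eqref{eq:normalized} if the initial metric has variable negative curvature \cite{Manning2004}. The theorems of Katok and Hamilton need no curvature hypothesis, and to our knowledge it has remained open whether Manning's theorem needs one. We show that it does not.

\begin{theorem}\label{thm:surface}
Let $M$ be a closed connected surface with $\chi(M)<0$. Let $g(t)$ solve \eqref{eq:normalized}, where $g(0)$ has area $2\pi|\chi(M)|$ and nonconstant curvature. Then $h(t)=h(g(t))$ is strictly decreasing on $[0,\infty)$. More precisely, for $0\le t_1<t_2$,
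\begin{equation}\label{eq:surface}
 0<1-h(t_2)^{-2}<e^{-2(t_2-t_1)}\bigl(1-h(t_1)^{-2}\bigr).
\end{equation}
The estimate is optimal on every orientable surface of genus at least two: for each $c\in(0,1)$ there is a sequence of such flows whose entropies satisfy $1-h_j(t)^{-2}\to ce^{-2t}$ for all $t\ge0$.
\end{theorem}

Manning's proof rests on the Katok--Knieper--Weiss formula \cite{KKW}, which expresses the derivative of the topological entropy $\htop$ of the geodesic flow as an integral against the measure of maximal entropy. For a general metric, $\htop$ can exceed $h$, and the formula does not compute the derivative of $h$. We work directly with minimizing geodesics in $\widetilde M$.

In dimension three, an arbitrary initial metric may develop singularities, and there is a corresponding estimate through surgery. For a disconnected closed manifold, let $h$ be the largest entropy of a component. We set $h(\emptyset)=0$ and $0^{-2}=+\infty$.

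\begin{theorem}\label{thm:surgery}
Let $g(t)$, $t\ge0$, be a Ricci flow with surgery starting from a closed orientable three-manifold, with sufficiently small cutoff parameter as in Proposition~\ref{prop:surgery-facts}. Then $h(g(t))^{-2}-t$ is nondecreasing on $[0,\infty)$.
\end{theorem}

Both theorems rest on the following inequality, valid in every dimension.

\begin{theorem}\label{thm:sharp}
Let $g(t)$, $t\in[t_1,t_2]$ with $t_1<t_2$, solve $\partial_tg=-2\Ric$ on a closed connected $n$-manifold, and suppose that $h(g(t_1))>0$. Then
\begin{equation}\label{eq:sharp}
 h(g(t_2))^{-2}\ge h(g(t_1))^{-2}+\frac2{n-1}(t_2-t_1).
\end{equation}
Equality holds if and only if $g(t_1)$ has constant negative sectional curvature.
\end{theorem}

Theorem~\ref{thm:surface} also gives information about topological entropy.

\begin{corollary}\label{cor:top}
In the setting of Theorem~\ref{thm:surface}, suppose that $g(t_2)$ has no conjugate points. Then $\htop(g(t_2))<\htop(g(t_1))$ for every $t_1<t_2$.
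\end{corollary}

Manning also asked what happens in higher dimensions, and Thompson gave a sufficient condition for monotonicity in negative curvature \cite{Thompson}. The next criterion makes no assumption on sectional curvature. We write $\overline R$ for the average scalar curvature.

\begin{corollary}\label{cor:higher}
Let $(M^n,g_0)$ be a closed connected hyperbolic manifold with $n\ge3$. Let $g(t)$ solve $\partial_tg=-2\Ric+\frac2n\overline Rg$ on $M$, with $\vol(g(0))=\vol(g_0)$. Then $h(g(t))$ is strictly decreasing on every interval on which $\overline R>-n(n-1)$. In particular, this holds for small $t$ whenever $g(0)\ne g_0$ is conformal to $g_0$.
\end{corollary}

\begin{remark}
For $n\ge3$ we do not assert that the volume-normalized flow always decreases entropy. On surfaces, the Gauss--Bonnet theorem fixes $\overline R$, which is why Theorem~\ref{thm:surface} is unconditional.
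\end{remark}

The idea of the proof of Theorem~\ref{thm:sharp} is as follows. The sphere of directions at $o$ has finite measure. Hence most of the volume at distance $r$ lies where the Jacobian of $\exp_o$ is at least $e^{(h-\varepsilon)r}$. The Riccati equation then forces the average of $\Ric$ along the minimizing geodesic to such a point to be at most $-h^2/(n-1)$, up to a small error. These geodesics were therefore shorter at slightly earlier times, so the entropy was larger. In the borderline case they equidistribute to a measure satisfying Pesin's formula, and the Ledrappier--Young theorem \cite{LedrappierYoung} leads to constant curvature.

Integrating the Riccati equation along geodesics goes back to Hopf \cite{Hopf}, and it is also the mechanism in Manning's argument. The monotonicity theorems for Liouville entropy \cite{BEHM} and for harmonic entropy and linear drift \cite{BEH} likewise assume negative curvature. Jane constructed a surface on which Ricci flow increases the topological entropy \cite{Jane}. Our equality case may be compared with the entropy rigidity theorem of Ledrappier--Wang, which assumes a pointwise lower Ricci bound \cite{LedrappierWang}. Bounds for $\int\Ric$ along a shortest curve were used to control lengths under Ricci flow by Ilmanen--Knopf \cite{IlmanenKnopf}, and by Chow--Wan for the systole \cite{ChowWan}. To cross surgery times, we use Chow--Wan's device of pushing loops out of the surgery caps.

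\section{Entropy and Ricci curvature along minimizing geodesics}\label{sec:static}

In this section the metric $g$ is fixed. Let $\phi^s$ be the geodesic flow on the unit tangent bundle $SM$. For a unit vector $v$, let $\gamma_v$ be its geodesic and let $\mathcal R_v(s)$ be the Jacobi operator on $\dot\gamma_v(s)^\perp$, written in a parallel orthonormal frame. Let $A$ solve $A''+\mathcal R_vA=0$ with $A(0)=0$ and $A'(0)=I$. Before the first conjugate point, set
\[
 J=\det A,\qquad U=A'A^{-1},\qquad H=\tr U=(\log J)'.
\]
Thus $J$ is the volume density in polar coordinates, $U$ is symmetric, and
\begin{equation}\label{eq:riccati}
 U'+U^2+\mathcal R_v=0.
\end{equation}
Matrix norms are Hilbert--Schmidt norms. We begin with an estimate along a single geodesic.

\begin{lemma}\label{lem:riccati}
For each $k>0$ there is a constant $C=C(g,k)$ with the following property. If $r\ge2$ and no point of $\gamma_v((0,r])$ is conjugate to $\gamma_v(0)$ along $\gamma_v$, then
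\begin{equation}\label{eq:one-geodesic}
 \int_0^r\Ric(\dot\gamma_v,\dot\gamma_v)\,ds+\int_1^{r-1}|U-kI|^2\,ds
 \le(n-1)k^2r-2k\log J(r)+C.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\kappa>0$ with $|\Ric(w,w)|\le(n-1)\kappa^2$ for all unit vectors $w$. The trace of \eqref{eq:riccati} is
\begin{equation}\label{eq:trace}
 H'+|U|^2+\Ric(\dot\gamma_v,\dot\gamma_v)=0.
\end{equation}
Hence $H'+H^2/(n-1)\le(n-1)\kappa^2$, and comparison gives
\[
 -(n-1)\kappa\coth\bigl(\kappa(r-s)\bigr)\le H(s)\le(n-1)\kappa\coth(\kappa s),
 \qquad 0<s<r.
\]
The lower bound holds because otherwise $H$ would tend to $-\infty$ before time $r$. In particular, $|H|\le C$ on $[1,r-1]$ and $H\le C$ on $[r-1,r]$. Also $J(1)\le C$. Therefore
\[
 \int_1^{r-1}H\,ds=\log J(r-1)-\log J(1)\ge\log J(r)-C.
\]
Integrating \eqref{eq:trace} over $[1,r-1]$ gives
\[
 \int_0^r\Ric(\dot\gamma_v,\dot\gamma_v)\,ds+\int_1^{r-1}|U|^2\,ds\le C.
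\]
Now use $|U-kI|^2=|U|^2-2kH+(n-1)k^2$.
\end{proof}

The next lemma will identify the equality case. For $k>0$, define the compact invariant set
\[
 \Lambda_k=\{v\in SM:\mathcal R_v(s)=-k^2I\text{ for all }s\in\R\}.
\]

\begin{lemma}\label{lem:rigidity}
Suppose that $\Lambda_k$ carries a $\phi^1$-invariant probability measure $\mu$ with entropy $h_\mu(\phi^1)\ge(n-1)k$. Then $g$ has constant sectional curvature $-k^2$.
\end{lemma}

\begin{proof}
Along a geodesic in $\Lambda_k$, the normal Jacobi fields are $e^{ks}P+e^{-ks}Q$ with $P$ and $Q$ parallel. Thus $\Lambda_k$ is a uniformly hyperbolic set for the flow, and the positive Lyapunov exponents on it sum to $(n-1)k$. By Ruelle's inequality \cite{Ruelle}, every invariant probability measure on $\Lambda_k$ has entropy at most $(n-1)k$. Passing to an ergodic component, we may assume that $\mu$ is ergodic with entropy exactly $(n-1)k$.

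We use the following result \cite[Theorem~A and Corollary~6.1.4]{LedrappierYoung}. If the entropy of an ergodic measure for a $C^2$ diffeomorphism of a closed manifold equals the sum of its positive Lyapunov exponents, then its conditional measures on unstable manifolds have strictly positive densities with respect to leaf volume. Since $\Lambda_k$ is closed and has full measure, it follows that $\Lambda_k$ contains an open neighborhood $N$ of some point $v$ in the strong unstable manifold of $v$. Here $N$ is a smooth $(n-1)$-manifold.

Define $\Psi:\R\times N\to M$ by $\Psi(s,w)=\gamma_w(s)$. A nonzero vector in $T_wN$ determines a nonzero Jacobi field along $\gamma_w$ that tends to zero as $s\to-\infty$. Since $w\in\Lambda_k$, this field equals $e^{ks}P$ with $P$ parallel and normal. Consequently $\Psi$ is a local diffeomorphism, and
\[
 \Psi^*g=ds^2+e^{2ks}g_N
\]
for a Riemannian metric $g_N$ on $N$.

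If $n\ge3$, planes tangent to $\{s\}\times N$ have curvature $e^{-2ks}\sec_{g_N}-k^2$. The curvature of $g$ is bounded, so letting $s\to-\infty$ shows that $g_N$ is flat. If $n=2$, flatness is automatic. In either case $\Psi^*g$ has constant curvature $-k^2$.

It remains to see that $\Psi$ is onto. Fix $D>\operatorname{diam}(M,g)$. The $\Psi^*g$-ball of radius $D$ about $(s,v)$ lies in
\[
 [s-D,s+D]\times B_{g_N}\bigl(v,De^{-k(s-D)}\bigr),
\]
which is relatively compact for large $s$. For such $s$, every geodesic of length less than $D$ starting at $\Psi(s,v)$ lifts through $\Psi$. Hence $\Psi$ is onto.
\end{proof}

Fix $o\in\widetilde M$. For a measurable set $X\subset\widetilde M$, define its growth rate by
\[
 \omega(X)=\limsup_{r\to\infty}\frac1r\log\vol\bigl(X\cap B(o,r)\bigr).
\]
Then $\omega(X\cup Y)=\max\{\omega(X),\omega(Y)\}$. Let $\mathcal D$ be the complement of $o$ and its cut locus. It has full measure, so $\omega(\mathcal D)=h(g)$. For $x\in\mathcal D$, let $r(x)=d(o,x)$, let $\gamma_x$ be the unit-speed minimizing geodesic from $o$ to $x$, and let $J(x)$ be the value of $J$ at its endpoint. For $b\in\R$, set
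\[
 \mathcal G_b=\Bigl\{x\in\mathcal D:\int_0^{r(x)}\Ric(\dot\gamma_x,\dot\gamma_x)\,ds\le-b\,r(x)\Bigr\}.
\]

\begin{proposition}\label{prop:growth}
Suppose that $h=h(g)>0$.
\begin{enumerate}[label=(\roman*)]
\item For every $b<h^2/(n-1)$, we have $\omega(\mathcal G_b)=h$.
\item If $g$ does not have constant negative curvature, then $\omega(\mathcal G_b)=h$ for some $b>h^2/(n-1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $k=h/(n-1)$. For $0<a<h$, let $S_a=\{x\in\mathcal D:J(x)\le e^{ar(x)}\}$. Polar coordinates give
\[
 \vol\bigl(S_a\cap B(o,r)\bigr)\le|S^{n-1}|\int_0^re^{as}\,ds,
\]
so $\omega(S_a)\le a<h$. If $x\in\mathcal D\setminus S_a$ and $r=r(x)\ge2$, Lemma~\ref{lem:riccati} gives
\begin{equation}\label{eq:large-jacobian}
 \int_0^r\Ric(\dot\gamma_x,\dot\gamma_x)\,ds+\int_1^{r-1}|U-kI|^2\,ds\le-k(2a-h)r+C.
\end{equation}
Given $b<kh$, choose $a$ with $k(2a-h)>b$. Then $\mathcal G_b$ contains $\mathcal D\setminus S_a$ up to a bounded set. This proves (i).

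For (ii), suppose that $\omega(\mathcal G_b)<h$ for every $b>kh$. We construct a measure to which Lemma~\ref{lem:rigidity} applies. Choose positive numbers $a_j\uparrow h$ and $b_j\downarrow kh$, both strictly monotone. The set $\mathcal D\setminus(S_{a_j}\cup\mathcal G_{b_j})$ has growth rate $h>a_j$. Hence there are integers $m_j\to\infty$, $m_j\ge3$, such that
\[
 X_j=\bigl\{x\in\mathcal D\setminus(S_{a_j}\cup\mathcal G_{b_j}):m_j\le r(x)<m_j+1\bigr\}
\]
has volume at least $e^{a_jm_j}$. Write $W=U-kI$. By \eqref{eq:large-jacobian}, along $\gamma_x$ for every $x\in X_j$,
\begin{equation}\label{eq:defect}
 \int_1^{m_j-1}|W|^2\,ds\le\bigl(b_j-k(2a_j-h)\bigr)(m_j+1)+C=:\varepsilon_jm_j,
 \qquad \varepsilon_j\to0.
\end{equation}

Choose a maximal $6$-separated subset of $X_j$, and let $E_j\subset SM$ consist of the projections of the corresponding vectors $\dot\gamma_x(0)$. Balls of radius $6$ in $\widetilde M$ have uniformly bounded volume, so $\#E_j\ge c\,e^{a_jm_j}$ with $c>0$ independent of $j$.

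Fix $0<\eta_0<\min\{1,\operatorname{inj}(M,g)\}$. For distinct chosen points $x$ and $y$, the distance $d(\gamma_x(s),\gamma_y(s))$ is zero at $s=0$ and at least $2$ at $s=m_j-1$. At some intermediate time it equals $\eta_0$, and then so does the distance between the projected points in $M$. By uniform continuity of $\phi^s$ for $s\in[0,1]$, there is an $\eta>0$, independent of $j$, such that $E_j$ is $(m_j,\eta)$-separated for $\phi^1$. Set
\[
 \mu_j=\frac1{m_j\,\#E_j}\sum_{v\in E_j}\sum_{i=0}^{m_j-1}\delta_{\phi^iv}.
\]
By Misiurewicz's argument for the variational principle \cite[Lemma~4.5.2]{KatokHasselblatt}, a subsequence converges to a $\phi^1$-invariant probability measure $\mu$ with
\[
 h_\mu(\phi^1)\ge\limsup_{j\to\infty}\frac1{m_j}\log\#E_j\ge h=(n-1)k.
\]

We claim that $\mu$ is supported in $\Lambda_k$. For $\zeta\in C_c^\infty((0,1))$, define the continuous function
\[
 G_\zeta(v)=\Bigl|\int_0^1\zeta(s)\bigl(\mathcal R_v(s)+k^2I\bigr)\,ds\Bigr|,\qquad v\in SM.
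\]
Equation \eqref{eq:riccati} reads $\mathcal R_v+k^2I=-W'-2kW-W^2$. Integration by parts therefore gives, for $v\in E_j$ and $1\le i\le m_j-2$,
\[
 G_\zeta(\phi^iv)\le C_\zeta\int_i^{i+1}\bigl(|W|+|W|^2\bigr)\,ds.
\]
Summing over $i$ and using \eqref{eq:defect} and the Cauchy--Schwarz inequality, we find
\[
 \int G_\zeta\,d\mu_j\le C_\zeta\bigl(\varepsilon_j^{1/2}+\varepsilon_j\bigr)+\frac{2\max G_\zeta}{m_j}\longrightarrow0.
\]
Thus every $G_\zeta$ vanishes on the support of $\mu$. For $v$ in this support, $\mathcal R_v=-k^2I$ on $[0,1]$, and by invariance on all of $\R$. This proves the claim. Lemma~\ref{lem:rigidity} now shows that $g$ has constant negative curvature, which proves (ii).
\end{proof}

Finally, we recall Katok's inequality \cite{Katok} and his averaging argument, in the form needed here.

\begin{lemma}\label{lem:katok}
If $M$ is a closed surface with $\chi(M)<0$ and $g$ has area $2\pi|\chi(M)|$, then $h(g)\ge1$.
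\end{lemma}

\begin{proof}
Write $g=\rho^2g_0$ with $g_0$ hyperbolic and $\rho>0$. The two metrics have the same area, so the $g_0$-average of $\rho$ is at most $1$. By Birkhoff's theorem, the time average of $\rho$ along $g_0$-geodesics is at most $1$ on a set of positive Liouville measure.

Fix $\varepsilon>0$. There are then a point $o$, a number $r_0$, and a set of directions at $o$ of positive measure, such that the $g_0$-geodesic segment of length $r\ge r_0$ in each of these directions has $g$-length at most $(1+\varepsilon)r$. For large $r$, the $g$-ball of radius $(1+\varepsilon)r$ about $o$ in $\widetilde M$ thus has $g_0$-area at least $ce^r$, with $c>0$. The area forms are uniformly comparable, so $h(g)\ge1/(1+\varepsilon)$.
\end{proof}

\section{Entropy estimates along Ricci flow}\label{sec:flow}

\subsection{Conventions}

For $\alpha\in\pi_1(M,p)$, let $|\alpha|_g$ be the least length of a loop at $p$ representing $\alpha$. Since the deck group acts cocompactly on $\widetilde M$,
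\begin{equation}\label{eq:count}
 h(g)=\lim_{r\to\infty}\frac1r\log\#\{\alpha\in\pi_1(M,p):|\alpha|_g\le r\}.
\end{equation}
In particular, for $\lambda>0$,
\begin{equation}\label{eq:compare}
 h(\lambda^2g)=\lambda^{-1}h(g),\qquad g'\le g\ \Longrightarrow\ h(g')\ge h(g).
\end{equation}
Along a smooth family of metrics, $h$ is therefore locally Lipschitz, and it is either always positive or identically zero. At a singular time $T$ of a Ricci flow with surgery, $g(T)$ denotes the metric after surgery.

\subsection{The surgery construction}

We use Perelman's Ricci flow with $(r,\delta)$-cutoff \cite{Perelman}, in the version of Kleiner--Lott \cite{KleinerLott}. Theorem~\ref{thm:surgery} is invariant under parabolic rescaling, so we may normalize the initial metric as in \cite[Definition~77.1]{KleinerLott}. Only the following properties are needed.

\begin{proposition}\label{prop:surgery-facts}
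For every sufficiently small cutoff function $\delta$, a normalized closed orientable three-manifold is the initial slice of a Ricci flow with $(r,\delta)$-cutoff such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item The flow exists for all $t\ge0$, and its singular times do not accumulate in finite time. Between them it is a smooth Ricci flow on a closed manifold, possibly disconnected or empty.
\item Let $T$ be a singular time and $Y$ a component after surgery. The surgery caps in $Y$ form a finite, possibly empty, family of disjoint closed three-balls $D_i$. The set $V=Y\setminus\bigcup_i\interior D_i$ is identified with a compact submanifold of the manifold before surgery, and $g(t)|_V\to g(T)|_V$ smoothly as $t\uparrow T$.
\item The spheres $\partial D_i$ have pairwise disjoint collars $[0,10]\times S^2\subset V$, with $\partial D_i=\{0\}\times S^2$. On the $i$-th collar, $g(T)$-lengths agree up to a factor of $2$ with those of $\lambda_i^2(dz^2+2g_{S^2})$, for some $\lambda_i>0$.
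\end{enumerate}
\end{proposition}

\begin{proof}
For (i), see \cite[Proposition~77.2 and Lemma~73.7]{KleinerLott}. Statement (ii) is contained in \cite[Definitions~68.1 and~73.1]{KleinerLott}. Each cap is attached in its own horn to one half of a $\delta$-neck, and surgery does not alter the metric on $[0,\delta^{-1})\times S^2$ \cite[Lemma~72.24 and Definition~73.1]{KleinerLott}. After rescaling, this metric approaches $dz^2+2g_{S^2}$ as $\delta\to0$, which gives (iii).
\end{proof}

\subsection{Entropy estimates}

\begin{proposition}\label{prop:smooth}
Let $g(t)$ be a smooth Ricci flow on a closed connected $n$-manifold with $h(t)=h(g(t))>0$. At every interior time $t_0$ at which $h$ is differentiable,
\begin{equation}\label{eq:derivative}
 h'(t_0)\le-\frac{h(t_0)^3}{n-1}.
\end{equation}
The inequality is strict unless $g(t_0)$ has constant negative curvature.
\end{proposition}

\begin{proof}
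Apply Section~\ref{sec:static} to $g(t_0)$, and let $b$ satisfy $\omega(\mathcal G_b)=h(t_0)$. By Taylor's theorem and compactness, every $g(t_0)$-unit vector $v$ satisfies
\[
 |v|_{g(t_0-\tau)}\le1+\tau\Ric_{g(t_0)}(v,v)+C\tau^2
\]
for small $\tau>0$. Integrating along $\gamma_x$ gives
\[
 d_{g(t_0-\tau)}(o,x)\le(1-b\tau+C\tau^2)\,r(x),\qquad x\in\mathcal G_b.
\]
Hence the $g(t_0-\tau)$-ball of radius $(1-b\tau+C\tau^2)r$ about $o$ contains $\mathcal G_b\cap B_{g(t_0)}(o,r)$. The two volume forms are uniformly comparable on $\widetilde M$, so letting $r\to\infty$ yields
\[
 h(t_0)\le(1-b\tau+C\tau^2)\,h(t_0-\tau).
\]
Letting $\tau\downarrow0$, we obtain $h'(t_0)\le-b\,h(t_0)$. Both assertions now follow from Proposition~\ref{prop:growth}.
\end{proof}

The first step of the next proof is the shortening argument of \cite[Proposition~3.3]{ChowWan}, applied here to every element of the fundamental group.

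\begin{proposition}\label{prop:jump}
At every singular time $T$ of the flow in Proposition~\ref{prop:surgery-facts},
\[
 h(g(T))\le\liminf_{t\uparrow T}h(g(t)).
\]
\end{proposition}

\begin{proof}
There is nothing to prove if the slice after surgery is empty. Otherwise, let $Y$ be one of its components. Let $B_i$ be the three-ball formed by $D_i$ and its collar, and choose $p\in Y$ outside all the $B_i$.

Consider a rectifiable loop at $p$. An excursion of this loop into $\interior B_i$ that meets $D_i$ crosses the collar twice. By Proposition~\ref{prop:surgery-facts}(iii), its length is at least $10\lambda_i$, so there are only finitely many such excursions. The endpoints of each can be joined within $\partial B_i$ by a path of length at most $2\sqrt2\,\pi\lambda_i<10\lambda_i$. Substituting these paths preserves the homotopy class, because $B_i$ is simply connected. Thus every $\alpha\in\pi_1(Y,p)$ has a representative in $V$ of length at most $|\alpha|_{g(T)}$.

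The set $V$ is connected, so it lies in one component $Z$ of the manifold before surgery. Its boundary consists of two-spheres. By van Kampen's theorem, $\pi_1(V,p)\to\pi_1(Y,p)$ is an isomorphism, and $\pi_1(V,p)\to\pi_1(Z,p)$ is the inclusion of a free factor. We obtain an injection $\iota:\pi_1(Y,p)\to\pi_1(Z,p)$.

Fix $\varepsilon>0$. For $t<T$ close to $T$, we have $g(t)\le(1+\varepsilon)^2g(T)$ on $V$. Hence
\[
 |\iota(\alpha)|_{g(t)}\le(1+\varepsilon)|\alpha|_{g(T)}\qquad\text{for all }\alpha\in\pi_1(Y,p).
\]
By \eqref{eq:count}, $h(g(T)|_Y)\le(1+\varepsilon)h(g(t)|_Z)\le(1+\varepsilon)h(g(t))$. Let $t\uparrow T$, then let $\varepsilon\downarrow0$, and take the maximum over $Y$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The function $h^{-2}$ is Lipschitz on $[t_1,t_2]$. Proposition~\ref{prop:smooth} gives $(h^{-2})'\ge2/(n-1)$ almost everywhere, and integration proves \eqref{eq:sharp}.

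If equality holds in \eqref{eq:sharp}, it holds in \eqref{eq:derivative} almost everywhere. Then $g(t)$ has constant negative curvature for almost every $t$, and this curvature equals $-h(t)^2/(n-1)^2$. By continuity the same is true at $t_1$.

Conversely, suppose that $g(t_1)=a\,g_0$ with $g_0$ hyperbolic. Uniqueness of Ricci flow gives $g(t)=\bigl(a+2(n-1)(t-t_1)\bigr)g_0$. Since $h(g_0)=n-1$, equality holds in \eqref{eq:sharp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surgery}]
Between singular times, $h^{-2}-t$ is nondecreasing on each component: either Theorem~\ref{thm:sharp} applies, or the quantity is identically $+\infty$. The minimum over the components is then nondecreasing as well. By Proposition~\ref{prop:jump}, it does not jump down at a singular time. The theorem follows from Proposition~\ref{prop:surgery-facts}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
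Set $s=(e^{2t}-1)/2$ and $\widehat g(s)=e^{2t}g(t)$. Then $\widehat g$ is an unnormalized Ricci flow, and \eqref{eq:compare} gives
\begin{equation}\label{eq:rescale}
 E(t):=e^{2t}\bigl(1-h(t)^{-2}\bigr)=1+2s-h(\widehat g(s))^{-2}.
\end{equation}
The flow \eqref{eq:normalized} preserves the area $2\pi|\chi(M)|$, so $E\ge0$ by Lemma~\ref{lem:katok}.

No metric $g(t_0)$ has constant curvature. Otherwise it would be hyperbolic, and $\widehat g$ would agree at the corresponding time with the Ricci flow $(1+2s)g(t_0)$. Two Ricci flows on a closed manifold that agree at one time agree at all earlier times \cite{Kotschwar}, so $g(0)$ would be hyperbolic.

Theorem~\ref{thm:sharp} with $n=2$ now shows that $E$ is strictly decreasing. Being nonnegative, it is also strictly positive. This is \eqref{eq:surface}, and it implies that $h$ is strictly decreasing.

We turn to optimality. Let $M$ be orientable of genus at least two, fix $c\in(0,1)$, and put $a=1-c$. Choose an essential separating simple closed curve. Let $g_\ell$ be a hyperbolic metric for which this curve is a geodesic $\sigma$ of length $\ell$, and let $M_1$ and $M_2$ be its two sides. Each has area at least $2\pi$. By the collar theorem \cite[Theorem~4.1.1]{Buser}, $\sigma$ has an embedded collar of half-width $w_\ell$, where $\sinh w_\ell=1/\sinh(\ell/2)$. Each half of the collar has area $\ell\sinh w_\ell<2$, and $w_\ell\to\infty$ as $\ell\to0$.

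Fix a smooth function $\beta:\R\to[0,1]$ that equals $0$ near $(-\infty,0]$ and $1$ near $[1,\infty)$. Let $\varrho$ be the distance to $\sigma$. Define $\psi_\ell=0$ on $M_1$ and $\psi_\ell=\beta(\varrho/w_\ell)$ on $M_2$. Since $\Delta\varrho=\tanh\varrho$ in the collar away from $\sigma$, we have $\max|\Delta\psi_\ell|\to0$. The average $\overline\psi_\ell$ is at least $(2\pi-2)/(2\pi|\chi(M)|)$. Set
\[
 u_\ell=a+c\,\psi_\ell/\overline\psi_\ell,\qquad
 \varepsilon_\ell=a^{-1}\max|\Delta u_\ell|.
\]
Then $u_\ell g_\ell$ has area $2\pi|\chi(M)|$, and $\varepsilon_\ell\to0$. Since $u_\ell$ is not constant, this metric is not hyperbolic.

The unnormalized Ricci flow starting from $u_\ell g_\ell$ has the form $\widehat g_\ell(s)=u(s)g_\ell$, where $\partial_su=\Delta\log u+2$. The function $a+2s$ solves this equation, and $u_\ell+(2+\varepsilon_\ell)s$ is a supersolution. By the maximum principle,
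\[
 u\ge a+2s\ \text{ on }M,\qquad u\le a+(2+\varepsilon_\ell)s\ \text{ on }M_1.
\]
Because $M_1$ has geodesic boundary, $\pi_1(M_1,p)$ injects into $\pi_1(M,p)$, and the $g_\ell$-geodesic loops representing its elements stay in $M_1$. Let $\delta_\ell$ be the critical exponent of this Fuchsian subgroup. Equations \eqref{eq:count} and \eqref{eq:compare} give
\begin{equation}\label{eq:squeeze}
 \delta_\ell\bigl(a+(2+\varepsilon_\ell)s\bigr)^{-1/2}\le h(\widehat g_\ell(s))\le(a+2s)^{-1/2}.
\end{equation}

The cover of $(M,g_\ell)$ associated with this subgroup is $M_1$ with a funnel attached. The bottom of its spectrum is $\delta_\ell(1-\delta_\ell)$ if $\delta_\ell\ge1/2$, and is $1/4$ otherwise \cite[Theorem~2.17]{Sullivan}. The test function $(1-d(\cdot,M_1))_+$ has Rayleigh quotient at most $\ell\sinh(1)/(2\pi)$. Hence $\delta_\ell\to1$ as $\ell\to0$. By \eqref{eq:squeeze}, $h(\widehat g_\ell(s))^{-2}\to a+2s$. Thus \eqref{eq:rescale} gives $E(t)\to c$ for every $t\ge0$, as required.
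\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:top}]
Every metric satisfies $h\le\htop$ \cite{Manning1979}, and equality holds in the absence of conjugate points \cite{FreireMane}. Theorem~\ref{thm:surface} gives
\[
 \htop(g(t_2))=h(g(t_2))<h(g(t_1))\le\htop(g(t_1)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:higher}]
Write $g(t)=\lambda(t)\widehat g(s(t))$, where $\lambda'/\lambda=2\overline R/n$ and $s'=1/\lambda$. Then $\widehat g$ is an unnormalized Ricci flow. By \eqref{eq:compare} and \eqref{eq:derivative}, almost everywhere,
\[
 h'\le-h\left(\frac{h^2}{n-1}+\frac{\overline R}n\right).
\]
The theorem of Besson--Courtois--Gallot \cite{BCG} states that $h(g)^n\vol(g)\ge(n-1)^n\vol(g_0)$ for every metric $g$ on $M$. Since the volume is preserved, $h\ge n-1$. Hence $h'<0$ at almost every time with $\overline R>-n(n-1)$.

Finally, suppose that $g(0)=u^{4/(n-2)}g_0\ne g_0$. The volumes agree, so $u$ is not constant, and H\"older's inequality gives $\int_Mu^2\,d\vol_{g_0}\le\vol(g_0)$. Therefore
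\[
 \overline R(0)\vol(g_0)=\int_M\left(\frac{4(n-1)}{n-2}|\nabla u|^2-n(n-1)u^2\right)d\vol_{g_0}>-n(n-1)\vol(g_0),
\]
and the strict inequality persists for small $t$.
\end{proof}

\end{document}
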